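\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Hy}{\mathbb H}
\newcommand{\N}{\mathrm N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Nearly optimal restriction estimates]{Nearly optimal eigenfunction
restriction estimates on compact arithmetic manifolds with nonpositive
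sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed surface, a normalized eigenfunction of frequency $\lambda$ has
$L^2$ norm $O(\lambda^{1/4})$ on unit geodesic segments. Negative curvature
is known to give a logarithmic gain, while the expected bound is
$O(\lambda^\epsilon)$. We show that for every $\eta>0$ there is a closed
hyperbolic surface with an orthonormal basis of eigenfunctions, all of which
have $L^2$ norm $O(\lambda^\eta)$ on all unit geodesic segments. More
precisely, on a compact Shimura curve over a field with $r$ automorphisms,
every Hecke--Maass form satisfies this bound with
$\eta=O((\log r)^{-1/2})$. The result is unconditional. It comes with power
savings in $L^p$, and it extends to maximal flats in compact quotients of
products of hyperbolic planes. The proof uses an amplifier whose length is
the reciprocal of the angle to the geodesic. The necessary lower bound for
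Hecke eigenvalues at small primes comes from a large sieve inequality for
the conjugates of the form.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field with $r=|\Aut(F)|\ge2$, and let $B$ be
a quaternion division algebra over $F$ which splits at exactly $k\geq 1$ real
places $v_1,\dots,v_k$. Let $G$ be the algebraic group $B^\times/F^\times$,
and let $G(F)^+$ consist of the elements of totally positive reduced norm.
This group acts on $\Hy^k$, where $\Hy$ is the hyperbolic plane. Write $\A_f$
for the finite adeles of $F$. For a sufficiently small compact open subgroup
$U\subset G(\A_f)$, the space
\[
M=G(F)^+\backslash\bigl(\Hy^k\times G(\A_f)/U\bigr)
\]
is a finite disjoint union of closed manifolds of dimension $n=2k$ with
nonpositive sectional curvature. When $k=1$ these are hyperbolic surfaces.

Fix a finite set $S$ of primes of $F$, stable under $\Aut(F)$, such that $B$
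splits outside $S$ and $U=U_S\times\prod_{\fp\notin S}PGL_2(\mathcal O_\fp)$.
A \emph{Hecke--Maass form} is a joint eigenfunction $\phi_\lambda$ on $M$ of
the Laplacians of the $k$ factors and of the Hecke operators at the primes
outside $S$. Its frequency is defined by
$-\Delta\phi_\lambda=\lambda^2\phi_\lambda$. Such forms give an orthonormal
basis of $L^2(M)$. A \emph{unit flat} $\Sigma$ is a product
$\gamma_1\times\dots\times\gamma_k$ of unit geodesic segments of $\Hy$, mapped
to a component of $M$. For $k=1$ this is an arbitrary unit geodesic segment.
We prove the following.

\begin{theorem}\label{main}
There is a constant $C_k$, depending only on $k$, such that with
$\eta=C_k(\log r)^{-1/2}$ one has
\begin{equation}\label{L2}
\|\phi_\lambda\|_{L^2(\Sigma)}\lesssim\lambda^{\eta}\|\phi_\lambda\|_{L^2(M)}
\end{equation}
for every Hecke--Maass form with $\lambda\ge2$ and every unit flat $\Sigma$.
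More generally,
\begin{equation}\label{Lp}
\|\phi_\lambda\|_{L^p(\Sigma)}\lesssim
\lambda^{\frac{3k}4(\frac12-\frac1p)+\eta}\|\phi_\lambda\|_{L^2(M)},
\qquad 2\le p\le\infty .
\end{equation}
The implied constants depend only on $M$.
\end{theorem}

One may take $F=\Q(\cos\frac{2\pi}q)$ with $q$ a large prime, so that
$r=\frac{q-1}2$, and let $B$ ramify at all but $k$ real places and at no more
than one finite place. Thus $\eta$ can be made as small as we please. Write
$\mathcal T_w(\gamma)$ for the $w$-neighborhood of $\gamma$.

\begin{corollary}\label{cor}
For every $\eta>0$ there are a closed connected hyperbolic surface $X$ and an
orthonormal basis $\{e_j\}$ of $L^2(X)$, with $-\Delta e_j=\lambda_j^2e_j$,
such that
\begin{equation}\label{corest}
\|e_j\|_{L^2(\gamma)}\lesssim(1+\lambda_j)^\eta,\qquad
\frac1w\int_{\mathcal T_w(\gamma)}|e_j|^2\lesssim(1+\lambda_j)^{2\eta},
\end{equation}
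uniformly in $j$, in the unit geodesic segment $\gamma$, and in $0<w\le1$.
\end{corollary}

Averaging over $\gamma$ shows that $\sup_\gamma\|e_j\|_{L^2(\gamma)}\gtrsim1$,
so these bounds are optimal apart from $\eta$. The case $w=\lambda_j^{-1/2}$
is a nearly optimal Kakeya--Nikodym estimate.

Let us compare this with earlier work, for normalized eigenfunctions on
surfaces. Following Reznikov \cite{Re}, Burq, G\'erard and Tzvetkov
\cite{BGT} bounded $\|\phi_\lambda\|_{L^p(\gamma)}$ by $\lambda^{1/4}$ for
$2\le p\le4$, and by $\lambda^{\delta(p)}$ with $\delta(p)=\frac12-\frac1p$
for $p\ge4$. In nonpositive curvature, Chen \cite{Ch} used the method of
B\'erard \cite{Be} to gain $(\log\lambda)^{-1/2}$ for $p>4$, and she proved
the analogous result in all dimensions. For $p\le4$, gains of $o(1)$ or of a
power of $\log\lambda$ are in \cite{SZ,BS,Bl}. On hyperbolic surfaces one
expects $O(\lambda^\epsilon)$; see \cite{Re}, and the sup norm conjecture of
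Iwaniec and Sarnak \cite{IS}.

For Hecke--Maass forms on compact surfaces over $\Q$, Marshall \cite{Ma}
proved $\|\phi_\lambda\|_{L^2(\gamma)}\lesssim\lambda^{3/14+\epsilon}$
uniformly in $\gamma$. He reached $\lambda^{1/8+\epsilon}$ by assuming both
the Ramanujan conjecture and the lower bound
\begin{equation}\label{thick}
\sum_{P<p\le2P}|a(p)|\gtrsim_\epsilon P^{1-\epsilon}
\end{equation}
for the Hecke eigenvalues. The $L^4$ bound of Humphries and Khan \cite{HK},
inserted in an inequality of Bourgain \cite{Bo}, gives the exponent
$\frac18+\frac3{152}+\epsilon$ unconditionally. Hou and Huang \cite{HH} proved
related microlocal estimates, and Abou Ali \cite{AA} treated fixed closed
geodesics on the modular surface. On the surfaces considered here,
\eqref{L2} replaces these exponents by $\eta$, and \eqref{Lp} replaces the
logarithmic gain in \cite{Ch} by $\lambda^{-\delta(p)/4+\eta}$. The exponent
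$\frac38$ at $p=\infty$ is the one obtained conditionally in \cite{IS}.

We do not prove the bound $O(\lambda^\epsilon)$ on any one surface. Our
results concern Hecke eigenfunctions only, and they say nothing when $F=\Q$.

The proof uses the amplification method of \cite{IS}, with a frequency
decomposition along the geodesic as in \cite{Ma}. Waves which meet the
geodesic at angle $\theta$ cost a factor $\theta^{-1}$ in the square of the
norm. Counting the Hecke returns of all norms at once, we find that an
amplifier of length $\theta^{-1}$ recovers this whole factor, given a
substitute for \eqref{thick}. If the eigenvalues at small primes were mostly
small, the adjoint $L$-function would have a zero near $s=1$. All its
conjugates under $\Aut(F)$ would share this zero, and the large sieve rules
this out when $r$ is large. This use of the large sieve goes back to Linnik
(see \cite{DK}), and the gain from a large family of conjugates recalls the
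bounds for the least nonresidue of high order \cite{DE}. The log-free sieve
and the detection of zeros follow Gallagher \cite{Ga}, Soundararajan and
Thorner \cite{ST}, and Brumley, Thorner and Zaman \cite{BTZ}. We give these
arguments in full, because our constants must not depend on $[F:\Q]$.

\section{Set up of the proof of the restriction theorem}

We normalize $\|\phi_\lambda\|_{L^2(M)}=1$, and we may assume that $\lambda$
is large in terms of $M$. Implied constants may depend on $M$, and on
$\epsilon$ and $A$ where these occur. All ideals below are prime to $S$, and
$\N$ is the absolute norm.

Let $D_\fn=U\operatorname{diag}(\varpi_\fn,1)U$, where the idele $\varpi_\fn$
generates $\fn$ and is $1$ at $S$. Let $T_\fn$ be $(\N\fn)^{-1/2}$ times the
operator of summation over $D_\fn/U$. These operators are self-adjoint, and
\begin{equation}\label{hecke}
T_\fp T_\fq=T_{\fp\fq}\quad(\fp\ne\fq),\qquad
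T_\fp^2=T_{\fp^2}+1+(\N\fp)^{-1}.
\end{equation}
Write $T_\fp\phi_\lambda=a(\fp)\phi_\lambda$. The automorphisms of $F$ enter
only through the next statement, which is proved in Section~\ref{secHecke}.

\begin{proposition}\label{amp}
There is a constant $C_k'$, depending only on $k$, such that the following
holds with $\eta_0=C_k'(\log r)^{-1/2}$. If $\lambda$ is large and
$\lambda^{\eta_0}\le Y\le\lambda^k$, then there is
$P\in[Y\lambda^{-\eta_0},Y]$ for which
\[
\sum_{P<\N\fp\le2P}|a(\fp)|\gtrsim\frac P{\log\lambda}.
\]
\end{proposition}

We shall prove Theorem \ref{main} with $\eta=2\eta_0$. By H\"older's
inequality it is enough to treat $p=2$ and $p=\infty$.

Let $\frac14+t_i^2$ be the eigenvalue of $\phi_\lambda$ in the $i$-th factor.
Fix an even function $\rho\ge0$ with $\rho(0)=1$ and
$\hat\rho\in C_0^\infty(-\frac12,\frac12)$. If $t_i\ge2$, put
\[
h_i(\tau)=\bigl(\rho(\tau-t_i)+\rho(\tau+t_i)\bigr)^2 .
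\]
If $|t_i|<2$, which includes imaginary $t_i$, put $h_i(\tau)=2\rho(c\tau)^2$
with $c>0$ small and fixed. Then $h_i\ge0$ on $\R\cup i\R$ and
$h_i(t_i)\ge1$. The invariant kernel $K_i(z,w)$ on $\Hy$ with spherical
transform $h_i$ is smooth and real, and vanishes for $d(z,w)>1$. Put
$K(z,w)=\prod_iK_i(z_i,w_i)$ on $\Hy^k\times\Hy^k$.

Fix a component of $M$, namely the image of $\Hy^k\times\{g_f\}$, and set
\[
\Gamma(\fn)=G(F)^+\cap g_fD_\fn g_f^{-1},\qquad \Gamma=\Gamma(1),\qquad
\mathcal R(Y)=\bigcup_{\N\fn\le4Y^2}\Gamma(\fn).
\]
The union is disjoint, and the component is $\Gamma\backslash\Hy^k$. For a
finite complex measure $\mu$ on $\Hy^k$ with compact support, let
\[
I(\alpha)=\iint K(z,\alpha w)\,d\mu(z)\,d\bar\mu(w).
\]

\begin{lemma}\label{reduce}
Let $1\le Y\le\lambda^k$, and suppose that
\begin{equation}\label{hyp}
\sum_{\alpha\in\Gamma}|I(\alpha)|\lesssim Z,\qquad
\sum_{\alpha\in\mathcal R(Y)}|I(\alpha)|\lesssim ZY^2 .
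\end{equation}
Then
$\bigl|\int\phi_\lambda\,d\mu\bigr|^2\lesssim
\lambda^{3\eta_0}(\log\lambda)^2\,Z/Y$.
\end{lemma}

\begin{proof}
The operator $\mathcal K$ which $K$ induces on $L^2(M)$ is nonnegative and
commutes with the $T_\fn$. Its eigenvalue on $\phi_\lambda$ is at least $1$.
On our component, $T_\fn\mathcal K$ has kernel
$(\N\fn)^{-1/2}\sum_{\alpha\in\Gamma(\fn)}K(z,\alpha w)$. Integrate the
eigenfunction expansion of the kernel of $\mathcal K$ against
$\mu\otimes\bar\mu$, and drop all terms but one. This gives
$|\int\phi_\lambda d\mu|^2\lesssim Z$, which suffices if
$Y\le\lambda^{\eta_0}$.

Otherwise take $P$ from Proposition \ref{amp}, put
$\mathcal A=\sum_{P<\N\fp\le2P}\operatorname{sgn}(a(\fp))T_\fp$, and argue in
the same way with $\mathcal A^2\mathcal K$. By \eqref{hecke},
\[
\frac{P^2}{(\log\lambda)^2}\Bigl|\int\phi_\lambda\,d\mu\Bigr|^2
\lesssim P\sum_{\alpha\in\Gamma}|I(\alpha)|
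+\frac1P\sum_{\alpha\in\mathcal R(P)}|I(\alpha)|
\lesssim Z\Bigl(P+\frac{Y^2}P\Bigr).
\]
The lemma follows, since $Y\lambda^{-\eta_0}\le P\le Y$.
\end{proof}

To verify \eqref{hyp} we need to count. For $\alpha\in G(F)^+$, let
$\alpha_i\in SL_2(\R)$ represent its image at $v_i$.

\begin{lemma}\label{count}
Let $V_1,\dots,V_k$ be two-dimensional linear subspaces of $M_2(\R)$. Let
$R_i\ge1$, $d_i>0$ and $Y=R_1\cdots R_k$. The number of
$\alpha\in\mathcal R(Y)$ with $\|\alpha_i\|\lesssim1$ and
$\operatorname{dist}(\alpha_i,V_i)\lesssim d_i$ for all $i$ is
\[
\lesssim\prod_{i=1}^kR_i^2(1+R_id_i)^2,
\]
uniformly in the $V_i$.
\end{lemma}

\begin{proof}
Let $\alpha\in\Gamma(\fn)$ and let $\beta\in B^\times$ represent it. In
$B\otimes\A_f$ we have $\beta=z\beta'$. Here $z\in\A_f^\times$, the element
$\beta'$ lies in a fixed compact set, and the ideal of $\nr\beta'$ has norm
$\asymp\N\fn$. The class number is finite, so after multiplying $\beta$ by an
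element of $F^\times$ we may assume that $z$ lies in a fixed compact subset of
$\A_f^\times$. Then $\beta$ lies in a fixed $\mathcal O_F$-lattice of $B$, and
\[
\prod_{v\mid\infty}|\nr\beta|_v\asymp\N\fn\lesssim R_1^2\cdots R_k^2 .
\]
By Dirichlet's unit theorem we can multiply $\beta$ by a unit so that
$|\nr\beta|_{v_i}\lesssim R_i^2$ for each $i$, and $|\nr\beta|_v\lesssim1$ at
the other real places.

At those other places $\nr$ is positive definite, so $\beta$ is bounded. At
$v_i$ we have $\beta=\pm|\nr\beta|_{v_i}^{1/2}\alpha_i$, which has size
$O(R_i)$ and lies within $O(R_id_i)$ of $V_i$. Hence $\beta$ lies in a subset
of $B\otimes_\Q\R$ covered by $O(\prod_iR_i^2(1+R_id_i)^2)$ unit balls. Each
ball contains $O(1)$ points of the lattice.
\end{proof}

\section{Proof of the restriction theorem, for $n=2$}\label{sec2}

Here $k=1$, and we omit the index $i$. The local estimates that follow use
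only $2\le t\le\lambda$, and will be applied again in the next section. The
formulas for spherical functions can be found in \cite[Introduction]{He}. We
have
\begin{equation}\label{inv}
K(z,w)=\frac1{2\pi}\int_0^\infty h(\tau)\Phi_\tau(d(z,w))\,
\tau\tanh(\pi\tau)\,d\tau,
\end{equation}
where, by Mehler's formula, for $s>0$,
\[
\Phi_\tau(s)=\frac1{\pi\sqrt2}\int_{-s}^s
\frac{e^{i\tau v}\,dv}{\sqrt{\cosh s-\cosh v}}
=\int_{-1}^1e^{i\tau sy}\frac{m(s,y)}{\sqrt{1-y^2}}\,dy .
\]
The function $m$ is smooth on $\R\times[-1,1]$ and even in each variable.
This gives $|\Phi_\tau(s)|\lesssim(1+\tau|s|)^{-1/2}$ for $|s|\le1$, and hence
\begin{equation}\label{kernel}
|K(z,w)|\lesssim t\,(1+t\,d(z,w))^{-1/2}.
\end{equation}

Let $\gamma_0(s)=ie^s$ in the upper half plane. Fix a real
$b\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. A dyadic decomposition
about the points $\pm t$ divides $\R$ into $O(\log t)$ sets $\Omega$, each
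with a number $\theta\in[t^{-1/2},1]$, such that
\begin{itemize}
\item[(i)] $1+\bigl||\xi|-t\bigr|\gtrsim t\theta^2$ on $\Omega$;
\item[(ii)] if $\theta<1$, then either $|\xi-t|\lesssim t\theta^2$ on
$\Omega$, or $|\xi+t|\lesssim t\theta^2$ on $\Omega$.
\end{itemize}
Let $L^2_\Omega$ be the space of $f\in L^2(\R)$ with $\hat f$ supported in
$\Omega$. For $g\in SL_2(\R)$, define a form on $L^2_\Omega$ by
\[
J_g(f_1,f_2)=\iint K(\gamma_0(s),g\gamma_0(s'))\,
(bf_1)(s)\,\overline{(bf_2)(s')}\,ds\,ds' .
\]
It vanishes unless $g$ lies in a fixed compact set.

\begin{lemma}\label{local}
For all $g$ we have $\|J_g\|\lesssim\theta^{-1}$. For any $\epsilon,A>0$ we
have $\|J_g\|\lesssim\lambda^{-A}$, unless both off-diagonal entries of $g$
are $O(\theta\lambda^\epsilon)$.
\end{lemma}

\begin{proof}
The Fourier transform of $b\Phi_\tau$ at $\xi$ is
\[
\lesssim\int_{-1}^1\frac{(1+|\xi-\tau y|)^{-2}}{\sqrt{1-y^2}}\,dy
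\lesssim(1+\tau)^{-1/2}\bigl(1+\bigl||\xi|-\tau\bigr|\bigr)^{-1/2}.
\]
By \eqref{inv}, the Fourier transform of $K(\gamma_0(0),\gamma_0(s))$ is
therefore $O(W(\xi))$, where $W(\xi)=t^{1/2}(1+||\xi|-t|)^{-1/2}$. By (i),
$W(\xi)\lesssim\theta^{-1}(1+|\xi-\xi'|)^{1/2}$ whenever $\xi'\in\Omega$.
Plancherel's theorem and Young's inequality now give
\[
J_1(f,f)\lesssim\int W\,|\hat b*\hat f|^2\,d\xi\lesssim\theta^{-1}\|f\|_2^2 .
\]
Since $K$ is invariant and positive semidefinite,
$|J_g(f_1,f_2)|^2\le J_1(f_1,f_1)J_1(f_2,f_2)$. This proves the first claim.

For the second, we may assume that $g$ is bounded and
$\theta\lambda^\epsilon<1$, so that $t\ge\lambda^{2\epsilon}$. Taking complex
conjugates if necessary, we may also assume that $|\xi-t|\lesssim t\theta^2$
on $\Omega$. In \eqref{inv} only the range $|\tau-t|\le\lambda^\epsilon$
matters.

Pass to the disc model, with $\gamma_0(0)$ at the origin and with the forward
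and backward endpoints of $\gamma_0$ at the angles $\omega=0$ and
$\omega=\pi$. The Poisson kernel $\mathcal P$ satisfies
\[
\Phi_\tau(d(z,w))=\frac1{2\pi}\int_{-\pi}^{\pi}
\mathcal P(z,\omega)^{\frac12\mp i\tau}\,
\mathcal P(w,\omega)^{\frac12\pm i\tau}\,d\omega
\]
for \emph{either} choice of sign, and
$\mathcal P(gw,\omega)=\mathcal P(w,g^{-1}\omega)\mathcal P(g0,\omega)$.
So, for either sign, the contribution of $\Phi_\tau$ to $J_g(f_1,f_2)$ is
\begin{equation}\label{overlap}
\lesssim\int_{-\pi}^\pi|E_\pm f_1(\omega)|\,|E_\pm f_2(g^{-1}\omega)|\,d\omega,
\qquad
E_\pm f(\omega)=\int(bf)(s)\,\mathcal P_s^{\frac12\mp i\tau}\,ds,
\end{equation}
where
$\mathcal P_s=\mathcal P(\gamma_0(s),\omega)=(\cosh s-\sinh s\cos\omega)^{-1}$.

Write $f$ as the integral of its Fourier transform, noting that
$\|\hat f\|_1\lesssim t^{1/2}\|f\|_2$. The phase in $E_\pm f$ is
$\xi s\mp\tau\log\mathcal P_s$, and its derivative in $s$ is
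\[
\xi-\tau+\tau e^{\pm s}(1\mp\cos\omega)\mathcal P_s .
\]
We have $|\xi-\tau|\lesssim t\theta^2\lambda^\epsilon$. For the upper sign and
$\theta\lambda^\epsilon\le|\omega|\le\pi$, the derivative is thus
$\asymp t\omega^2\ge\lambda^{2\epsilon}$, and all higher derivatives are
$O(t\omega^2)$. Integration by parts shows that $E_+f$ is
$O(\lambda^{-A}\|f\|_2)$ outside the $\theta\lambda^\epsilon$-neighborhood of
$0$. In the same way, $E_-f$ is negligible outside the
$\theta\lambda^\epsilon$-neighborhood of $\pi$.

Using \eqref{overlap} once with each sign, we see that $J_g$ is negligible
unless $g$ moves both endpoints of $\gamma_0$ by $O(\theta\lambda^\epsilon)$.
In the upper half plane these endpoints are $0$ and $\infty$. Since $g$ is
bounded, this is the stated condition on its entries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n=2$]
A unit segment lifts to $g_0\gamma_0([0,1])$, with $g_0$ in a fixed compact
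subset of $SL_2(\R)$. Fix one of the sets $\Omega$ and a unit vector
$f\in L^2_\Omega$. Let $\mu$ be the image of $b(s)f(s)\,ds$ under
$g_0\gamma_0$. Then $I(\alpha)=J_g(f,f)$ with $g=g_0^{-1}\alpha_1g_0$.

Take $Y=R_1=\theta^{-1}$, and let $V_1$ be the conjugate by $g_0$ of the space
of diagonal matrices. Lemma \ref{count} with $d_1=1$ shows that
$I(\alpha)\ne0$ for only $O(\lambda^2)$ elements of $\mathcal R(Y)$. By Lemma
\ref{local}, and Lemma \ref{count} with $d_1=\theta\lambda^\epsilon$, all but
$O(\lambda^{2\epsilon}Y^2)$ of these terms are negligible, and each of the
others is $O(\theta^{-1})$. Only $O(1)$ elements of $\Gamma$ contribute. Thus
\eqref{hyp} holds with $Z=\lambda^{2\epsilon}\theta^{-1}$, and Lemma
\ref{reduce} gives
\[
\Bigl|\int\phi_\lambda(g_0\gamma_0(s))\,b(s)f(s)\,ds\Bigr|^2
\lesssim\lambda^{3\eta_0+2\epsilon}(\log\lambda)^2 .
\]
Sum over the $O(\log\lambda)$ sets $\Omega$ and take $\epsilon$ small compared
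with $\eta_0$. By duality we obtain \eqref{L2}.

For $p=\infty$, let $\mu$ be the unit mass at $z=g_0i$. Let $V_1$ be the span
of $g_0SO(2)g_0^{-1}$, and let $Y=R_1=t^{1/4}$. If $d(z,\alpha z)\le d\le1$,
then $\operatorname{dist}(\alpha_1,V_1)\lesssim d$. Summing over dyadic
$d\in[t^{-1},1]$ and using \eqref{kernel}, we get
\begin{equation}\label{supsum}
\sum_{\alpha\in\mathcal R(Y)}|I(\alpha)|
\lesssim\sum_d(t/d)^{1/2}\,Y^2(1+Yd)^2\lesssim tY^2 .
\end{equation}
Lemma \ref{reduce} with $Z=t$ gives
$|\phi_\lambda(z)|\lesssim\lambda^{3/8+2\eta_0}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $M$ with $k=1$ and $r$ large, and let $X$ be a component. By strong
approximation, the reduced norm identifies the set of components with a finite
idele class group $\mathcal C$ which is unramified outside $S$. Multiplication
by a character $\chi$ of $\mathcal C$ takes Hecke--Maass forms to Hecke--Maass
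forms of the same frequency, replacing $a(\fp)$ by $\chi(\fp)a(\fp)$.

Let $E$ be the sum of the joint eigenspaces in one orbit of this action. Every
element of $E$ is an orthogonal sum of at most $|\mathcal C|$ Hecke--Maass
forms, and so satisfies \eqref{L2}. The function $1_X$ is a linear combination
of characters, so $1_XE\subset E$. Orthonormal bases of the spaces $1_XE$
together form the required basis of $L^2(X)$. For the second bound in
\eqref{corest}, cover a lift of the tube by the geodesic segments
$g_0(x+ie^s)$, with $|s|\le2$ and $|x|\lesssim w$, and integrate in $x$.
\end{proof}

\section{Higher dimensions, $n=2k\ge4$}

In each factor with $t_i\ge2$ we use the decomposition of Section \ref{sec2}.
In a factor with $|t_i|<2$ we use the single set $\Omega_i=\R$, with
$\theta_i=1$; Lemma \ref{local} is trivial in that case. This divides $\R^k$
into $O((\log\lambda)^k)$ products $\Omega_1\times\dots\times\Omega_k$.

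Lift $\Sigma$ by the map $s\mapsto(g_{0,i}\gamma_0(s_i))_{i\le k}$, with all
$g_{0,i}$ bounded. Let $f$ be a unit vector in
$L^2_{\Omega_1}\otimes\dots\otimes L^2_{\Omega_k}$, and let $\mu$ be the image
of $f(s)\prod_ib(s_i)\,ds$. Then $I(\alpha)$ is the value at $(f,f)$ of the
tensor product of the forms $J_{g_i}$, where
$g_i=g_{0,i}^{-1}\alpha_ig_{0,i}$. The norm of a tensor product is the product
of the norms. Put
\[
R_i=\theta_i^{-1},\qquad Y=R_1\cdots R_k\le\lambda^{k/2}.
\]
By Lemma \ref{local}, $|I(\alpha)|\lesssim Y$. Moreover $I(\alpha)$ is
negligible unless every $g_i$ is within $O(\theta_i\lambda^\epsilon)$ of the
diagonal matrices. Lemma \ref{count} bounds the number of such
$\alpha\in\mathcal R(Y)$ by $O(\lambda^{2k\epsilon}Y^2)$, and the number of all
nonzero terms by $O(Y^4)$. Hence \eqref{hyp} holds with
$Z=\lambda^{2k\epsilon}Y$. Lemma \ref{reduce} and duality give \eqref{L2}.

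For $p=\infty$, put $\lambda_i=\max(1,|t_i|)$ and $R_i=\lambda_i^{1/4}$. The
bound \eqref{kernel} holds in each factor with $\lambda_i$ in place of $t$.
Decompose dyadically in each distance $d(z_i,\alpha_iz_i)$ and apply Lemma
\ref{count}. The resulting sum is a product of $k$ sums of the form
\eqref{supsum}, so \eqref{hyp} holds with $Z=\prod_i\lambda_i$ and
$Y=Z^{1/4}$. Therefore
$|\phi_\lambda(z)|\lesssim\lambda^{3k/8+2\eta_0}$. This proves Theorem
\ref{main} in all dimensions, subject to Proposition \ref{amp}.

\begin{remark}
A bounded piece of a totally geodesic hypersurface $\gamma\times\Hy^{k-1}$ is
foliated by flats. Hence \eqref{L2} holds on these hypersurfaces as well. The
general exponent of \cite{BGT} for hypersurfaces is $\frac14$.
\end{remark}

\section{Proof of the lower bound for Hecke eigenvalues}\label{secHecke}

In this section \emph{the constants $C,C_0,C_1,c_0$ depend only on $k$}, and
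$C$ may change from line to line. The symbols $O(\cdot)$, $\lesssim$ and
$o(1)$ refer to $\lambda\to\infty$ with $M$ fixed. Put $\ell=\log\lambda$. We
may assume that $r$ is large in terms of $k$, since Proposition \ref{amp} is
empty when $\eta_0>k$.

By the Jacquet--Langlands correspondence \cite{JL}, the $a(\fp)$ are the Hecke
eigenvalues of a cuspidal representation $\pi$ of $GL_2$ over $F$. It has
trivial central character and bounded conductor, and is unramified outside
$S$. Its spectral parameter at $v_i$ is $t_i$, and at the other real places it
is the discrete series of weight $2$.

We use the adjoint lift of Gelbart and Jacquet \cite{GJ}. If $\pi$ is not
dihedral, then $\Pi=\Ad\pi$ is cuspidal on $GL_3$, and we put $\chi=0$. If
$\pi$ is dihedral, then $\Ad\pi=\chi\boxplus\Pi$ with $\Pi$ on $GL_2$, where
$\chi$ is one of the finitely many nontrivial quadratic characters unramified
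outside $S\cup\infty$. This $\Pi$ is cuspidal too. Otherwise $\Ad\pi$ would be
a sum of quadratic characters, which is impossible because
$\max|t_i|\asymp\lambda$ is large. In both cases $\Pi$ is self-dual, its Hecke
eigenvalues $c(\fp)$ are real, and
\begin{equation}\label{square}
a(\fp)^2=1+\chi(\fp)+c(\fp).
\end{equation}
By \cite{BB}, the Satake parameters of $\Pi$ at $\fp$ are at most
$(\N\fp)^{7/32}$ in absolute value.

Each $\sigma\in\Aut(F)$ gives a cuspidal representation $\Pi^\sigma$ with
eigenvalues $c_\sigma(\fp)=c(\sigma\fp)$. If $\Pi^\sigma\cong\Pi$, then
$\sigma$ takes a place with the largest $|t_i|$ to one of $v_1,\dots,v_k$.
Since $\Aut(F)$ acts freely on the real places, there are at most $k$ such
$\sigma$. We can therefore fix a set $\mathcal G\subset\Aut(F)$ of
\[
m\ge r/k
\]
elements for which the $\Pi^\sigma$ are pairwise nonisomorphic.

We recall the facts from Rankin--Selberg theory that we need; see \cite{MW},
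\cite[Chapter 5]{IK} and \cite{BTZ}. Let $\sigma,\sigma'\in\mathcal G$. The
function $L(s,\Pi^\sigma\times\Pi^{\sigma'})$ has the usual functional
equation and finite order. In $\re s>\frac12$ it is holomorphic, except for a
simple pole at $s=1$ when $\sigma=\sigma'$. (There is no other pole on
$\re s=1$, because the central characters have order at most two.) Unbounded
gamma parameters occur at no more than $2k$ places, so the analytic conductor
is $O(\lambda^{18k})$. The point is that this exponent is independent of $F$.
By the Phragm\'en--Lindel\"of principle, away from $s=1$,
\begin{equation}\label{convex}
L(s,\Pi^\sigma\times\Pi^{\sigma'})=O\bigl(\lambda^C(1+|s|)^{O(1)}\bigr),
\qquad \re s\ge\tfrac{31}{32}.
\end{equation}
The series $-\frac{L'}L(s,\Pi\times\Pi)$ has nonnegative coefficients, and the
Hadamard factorization bounds it by $(s-1)^{-1}+C\ell+O(1)$ for $1<s\le2$, as
in \cite[Section 2]{ST}. Adding the corresponding bound for $\zeta_F$, we
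obtain for large $\lambda$
\begin{equation}\label{RS}
\sum_\fp\frac{(1+c(\fp)^2)\log\N\fp}{(\N\fp)^{1+1/\ell}}\le C\ell .
\end{equation}

The first step is to show that the conjugates are nearly orthogonal on large
primes.

\begin{lemma}\label{sieve}
There is $C_0$ such that, for large $\lambda$ and all $x\ge\lambda^{C_0}$,
\[
\sum_{x<\N\fp\le ex}\Bigl|\sum_{\sigma\in\mathcal G}c_\sigma(\fp)\Bigr|^2
\le\frac{Cmx}{\log x}.
\]
\end{lemma}

\begin{proof}
In this proof $\fn$ and $\fd$ are squarefree, and $c_\sigma$ is extended
multiplicatively. Write
\[
\sum_{\fn:\ \fd\mid\fn}\frac{c_\sigma(\fn)c_{\sigma'}(\fn)}{(\N\fn)^s}
=L(s,\Pi^\sigma\times\Pi^{\sigma'})H_\fd(s).
\]
For $\re s\ge\frac{31}{32}$, the Euler factor of $H_\fd$ at $\fp\notin S$ is
$1+O((\N\fp)^{-17/16})$ if $\fp\nmid\fd$, and $O((\N\fp)^{-17/32})$ if
$\fp\mid\fd$. The factors at $S$ are bounded polynomials in $(\N\fp)^{-s}$. So
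$H_\fd$ is holomorphic and $O(1)$ there, uniformly in $\fd$.

Fix $w\in C_0^\infty(\frac12,3)$ with $w\ge1_{[1,e]}$, and put $w_0=\int w$.
Mellin inversion and \eqref{convex} give, for $y\ge1$,
\begin{equation}\label{type1}
\sum_{\fn:\ \fd\mid\fn}c_\sigma(\fn)c_{\sigma'}(\fn)\,
w\Bigl(\frac{\N\fn}y\Bigr)
=1_{\sigma=\sigma'}\,\kappa_\sigma\,g_\sigma(\fd)\,w_0\,y
+O(\lambda^Cy^{31/32}).
\end{equation}
Here $\kappa_\sigma\ge0$ is the residue for $\fd=1$, and $g_\sigma$ is
multiplicative with $g_\sigma(\fp)=c_\sigma(\fp)^2/(\N\fp+c_\sigma(\fp)^2)$.

Let $D=x^{1/100}$, and let $\beta_\sigma(\fd)$ be Selberg's weights for
$g_\sigma$, supported on $\N\fd\le D$; see \cite[Section 6.5]{IK}. They satisfy
$\beta_\sigma(1)=1$, $|\beta_\sigma|\le1$ and
\[
\sum_{\fd,\fd'}\beta_\sigma(\fd)\beta_\sigma(\fd')g_\sigma([\fd,\fd'])
=\frac1{Q_\sigma},\qquad
Q_\sigma=\sum_{\N\fd\le D}\frac{c_\sigma(\fd)^2}{\N\fd}\ge1 .
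\]
By positivity and \eqref{type1}, the sum in the lemma is at most
\[
\sum_\fn w\Bigl(\frac{\N\fn}x\Bigr)
\Bigl|\sum_{\sigma\in\mathcal G}c_\sigma(\fn)
\sum_{\fd\mid\fn}\beta_\sigma(\fd)\Bigr|^2
=w_0\,x\sum_{\sigma\in\mathcal G}\frac{\kappa_\sigma}{Q_\sigma}
+O(\lambda^CD^2x^{31/32}).
\]
For large $C_0$ the error is $o(x/\log x)$. Now take $\fd=1$ and
$\sigma=\sigma'$ in \eqref{type1}, and integrate against $y^{-2}dy$ over
$[\sqrt D,D/3]$. This gives
\[
\kappa_\sigma\log(\sqrt D/3)\le Q_\sigma+O(\lambda^CD^{-1/64})\le2Q_\sigma
\]
when $C_0$ is large. Hence $\kappa_\sigma/Q_\sigma\le C/\log x$, and the lemma
follows.
\end{proof}

Consider the signed measure on $(0,\infty)$ defined by
\[
\nu=\frac1\ell\sum_\fp\frac{c(\fp)\log\N\fp}{\N\fp}\,
\delta_{(\log\N\fp)/\ell}.
\]
Conjugate primes have equal norms. Therefore $\nu$ is unchanged if $c$ is
replaced by $m^{-1}\sum_{\sigma\in\mathcal G}c_\sigma$. From \eqref{RS}, and
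from Lemma \ref{sieve} together with the Cauchy--Schwarz inequality and the
prime ideal theorem, we get
\begin{equation}\label{nu}
|\nu|\bigl((0,C_0]\bigr)\le C,\qquad
|\nu|\bigl((u,u+\ell^{-1}]\bigr)\le\frac C{\ell\sqrt m}\quad(u\ge C_0).
\end{equation}
So $\nu$ is small beyond $C_0$. We use the zeros of $L(s,\Pi)$ to transfer
this information to the interval $(0,C_0]$.

Write the nontrivial zeros, with multiplicity, as $1+z/\ell$ with
$z\in\mathcal Z$. Then $\re z\le0$. The completed $L$-function is entire of
order one. For $1\le R\le\ell$, its Hadamard factorization at $s=1+R/\ell$,
together with \eqref{RS} and Stirling's formula, gives
\[
\sum_{z\in\mathcal Z}\re\frac1{R-z}\le C .
\]
Here, and below, the primes of $S$ and the higher prime powers contribute
$o(1)$, by the bounds for the local parameters. Every term is positive, and
those with $|z|\le R$ are at least $1/(4R)$. For $R>\ell$ the usual count of
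zeros gives $\#\{|z|\le R\}=O(R\log R)$. Thus, for each fixed $R\ge1$ and
large $\lambda$,
\begin{equation}\label{zeros}
\#\{z\in\mathcal Z:|z|\le R\}\le CR,\qquad
\sum_{z\in\mathcal Z,\ |z|>R}|z|^{-2}\le\frac CR .
\end{equation}

\begin{lemma}\label{free}
There is $c_0>0$ such that, for large $\lambda$, every $z\in\mathcal Z$
satisfies $|z|>c_0\log r$.
\end{lemma}

\begin{proof}
Let $R=c_0\log r\ge1$, which is independent of $\lambda$. Differentiate the
Hadamard expansion of $L'/L$ at $s=1+R/\ell$. The resulting derivatives of the
gamma terms are $O(1)$, so for each fixed $j\ge2$
\[
-\sum_{z\in\mathcal Z}(R-z)^{-j}
=\frac1{(j-1)!}\int_0^\infty u^{j-1}e^{-Ru}\,d\nu(u)+o(1).
\]
By \eqref{nu},
\begin{equation}\label{upper}
\Bigl|\sum_{z\in\mathcal Z}(R-z)^{-j}\Bigr|
\le\frac{C\,C_0^{j-1}}{(j-1)!}+\frac C{\sqrt m\,R^j}+o(1).
\end{equation}

We use the power sum theorem of S\'os and Tur\'an, in the form given in
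\cite[Section 4]{ST}: if $w_1,\dots,w_N\in\mathbb C$ and $J\ge N$, then
$|w_1^j+\dots+w_N^j|\ge(|w_1|/50)^j$ for some integer $j\in[J,2J]$.

Suppose that some $z_0\in\mathcal Z$ has $|z_0|\le R$, so that
$|R-z_0|\le2R$. Put $J=\lceil C_1R\rceil$ with $C_1$ large. By \eqref{zeros},
at most $J$ zeros satisfy $|R-z|\le200R$. For some $j\in[J,2J]$, their sum in
\eqref{upper} has absolute value at least $(100R)^{-j}$. By \eqref{zeros}
again, the other zeros contribute at most $CR(200R)^{-j}$. If $C_1$ is large
enough, this quantity and $CC_0^{j-1}/(j-1)!$ are each at most
$\frac14(100R)^{-j}$. For large $\lambda$, \eqref{upper} then forces
\[
Cm^{-1/2}\ge\tfrac14\,100^{-2J},\qquad\text{and so}\qquad
\log m\le CR=Cc_0\log r .
\]
The constant $C$ does not depend on $c_0$. Since $m\ge r/k$ and $r$ is large,
we have a contradiction when $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{amp}]
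Fix $\psi_0\in C_0^\infty(0,1)$ with $\psi_0\ge0$ and $\int\psi_0=1$. Write
$Y=\lambda^y$, where $\eta_0\le y\le k$, and put
$\psi(u)=\psi_0((y-u)/\eta_0)$. This function is supported in
$(y-\eta_0,y)\subset(0,k)$. The explicit formula \cite[Section 5.5]{IK} reads
\[
\int\psi\,d\nu=-\sum_{z\in\mathcal Z}\int\psi(u)e^{zu}\,du+o(1),
\]
uniformly in $y$. Since $\re z\le0$, two integrations by parts bound each
integral on the right by $C\eta_0^{-1}|z|^{-2}$. Lemma \ref{free} and
\eqref{zeros} give
\[
\Bigl|\int\psi\,d\nu\Bigr|\le\frac C{\eta_0\log r}+o(1)\le\frac{\eta_0}2,
\]
provided that $C_k'$ is large enough.

Put $p_\fp=\psi((\log\N\fp)/\ell)\,(\log\N\fp)/(\ell\,\N\fp)$. By the prime
ideal theorem for $F$ and for the finitely many characters $\chi$, we have
$\sum_\fp(1+\chi(\fp))p_\fp=\eta_0+o(1)$. Hence \eqref{square} and \eqref{RS}
yield
\[
\sum_\fp a(\fp)^2p_\fp\ge\frac{\eta_0}3,\qquad
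\sum_\fp a(\fp)^4p_\fp\le C .
\]
By H\"older's inequality $\sum_\fp|a(\fp)|p_\fp\gtrsim1$, and consequently
\[
\sum_{Y\lambda^{-\eta_0}<\N\fp\le Y}\frac{|a(\fp)|}{\N\fp}\gtrsim1 .
\]
This range is covered by $O(\log\lambda)$ intervals $(P,2P]$ with
$Y\lambda^{-\eta_0}\le P\le Y$. One of them satisfies
$\sum_{P<\N\fp\le2P}|a(\fp)|\gtrsim P/\log\lambda$. This proves the
proposition, and with it Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} D. Abou Ali, \emph{On the $L^2$-restriction norm problem for
closed geodesics on the modular surface}, arXiv:2211.04983.

\bibitem{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian
manifold without conjugate points}, Math. Z. 155 (1977).

\bibitem{Bl} M. Blair, \emph{On logarithmic improvements of critical geodesic
restriction bounds in the presence of nonpositive curvature}, Israel J. Math.
224 (2018).

\bibitem{BS} M. Blair and C. Sogge, \emph{Concerning Toponogov's theorem and
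logarithmic improvement of estimates of eigenfunctions}, J. Differential Geom.
109 (2018).

\bibitem{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over
number fields}, Ann. of Math. 174 (2011).

\bibitem{Bo} J. Bourgain, \emph{Geodesic restrictions and $L^p$-estimates for
eigenfunctions of Riemannian surfaces}, in Linear and Complex Analysis, Amer.
Math. Soc., 2009.

\bibitem{BTZ} F. Brumley, J. Thorner and A. Zaman, \emph{Zeros of
Rankin--Selberg $L$-functions at the edge of the critical strip}, J. Eur.
Math. Soc. 24 (2022).

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the
Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. 138 (2007).

\bibitem{Ch} X. Chen, \emph{An improvement on eigenfunction restriction
estimates for compact boundaryless Riemannian manifolds with nonpositive
sectional curvature}, Trans. Amer. Math. Soc. 367 (2015).

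\bibitem{DE} H. Davenport and P. Erd\H os, \emph{The distribution of quadratic
and higher residues}, Publ. Math. Debrecen 2 (1952).

\bibitem{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic
curves and mean-value estimates for automorphic representations}, Invent.
Math. 139 (2000).

\bibitem{Ga} P. Gallagher, \emph{A large sieve density estimate near
$\sigma=1$}, Invent. Math. 11 (1970).

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic
representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11
(1978).

\bibitem{He} S. Helgason, \emph{Groups and Geometric Analysis}, Academic
Press, 1984.

\bibitem{HH} J. Hou and X. Huang, \emph{$L^q$-norm bounds for arithmetic
eigenfunctions via microlocal Kakeya--Nikodym estimate}, arXiv:2602.05697.

\bibitem{HK} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic
forms via spectral reciprocity}, Proc. London Math. Soc. (2025).

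\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer.
Math. Soc., 2004.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of
eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem{JL} H. Jacquet and R. Langlands, \emph{Automorphic Forms on $GL(2)$},
Lecture Notes in Math. 114, Springer, 1970.

\bibitem{Ma} S. Marshall, \emph{Geodesic restrictions of arithmetic
eigenfunctions}, Duke Math. J. 165 (2016).

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel
de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{Re} A. Reznikov, \emph{Norms of geodesic restrictions for
eigenfunctions on hyperbolic surfaces and representation theory},
arXiv:math/0403437.

\bibitem{SZ} C. Sogge and S. Zelditch, \emph{On eigenfunction restriction
estimates and $L^4$-bounds for compact surfaces with nonpositive curvature},
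in Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press,
2014.

\bibitem{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without
a Ramanujan hypothesis}, with an appendix by F. Brumley, Duke Math. J. 168
(2019).

\end{thebibliography}

\end{document}
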